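\documentclass[reqno,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Loc}{Loc}

\begin{document}

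\title[Inviscid limit beyond blow-up for CGL equations]
{Anomalous dissipation and the inviscid limit beyond blow-up for cubic
complex Ginzburg--Landau equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inviscid limit of the cubic complex Ginzburg--Landau equation at
and after the blow-up time of the limiting focusing Schr\"odinger equation.
In the energy-critical dimension \(d=4\), we construct a smooth datum,
independent of the viscosity, whose unforced viscous evolutions lose all their
mass at one point of spacetime as the viscosity vanishes. In dimension
\(d=3\), where the equation has the scaling and the energy identity of the
Navier--Stokes system, we prove anomalous dissipation for an open set of radial
\(H^1\) data and identify the limit for all time. Every family of Leray
solutions converges to the Schr\"odinger solution that discards the
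concentrated mass and restarts from what remains. Both results come from a
stability estimate for collapsing rings that is uniform in the viscosity. At
zero viscosity, this estimate proves that collapsing ring blow-up for the 3D
cubic Schr\"odinger equation is stable in the radial class.

\medskip
\noindent\textbf{Keywords}: Complex Ginzburg--Landau equation, inviscid limit,
anomalous dissipation, collapsing ring, stable blow-up.

\smallskip
\noindent\textbf{Mathematics Subject Classification (2020).} Primary 35Q56;
Secondary 35B25, 35B44, 35Q55.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

As the viscosity vanishes, solutions of the complex Ginzburg--Landau (CGL)
equation approach a solution of the nonlinear Schr\"odinger (NLS) equation for
as long as the latter is regular. At the energy-critical exponent, Gao, Xin,
and Zheng \cite{GXZ} proved this in \(H^1\), on compact subintervals of the
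maximal lifespan. In the focusing case the lifespan can be finite, and one
reason for adding viscosity is to get past its end. What does the viscous flow
do there, and does it have a limit afterwards? We answer these questions for a
class of radial collapses.

We consider
\begin{equation}\label{eq:cgl}
 \partial_tu=(\eps+i)\Delta u+2i|u|^2u,
 \qquad x\in\R^d,\quad d\in\{3,4\},\quad 0\le\eps\le1.
\end{equation}
The factor \(2\) is a normalization, and \(\eps=0\) gives the focusing cubic
NLS. For \(d=4\) the equation is energy-critical. After conjugation and
rescaling, it is the focusing family of \cite{GXZ} with a purely imaginary
nonlinear coefficient. Solutions in \(H^1\) satisfy
\begin{equation}\label{eq:mass}
 \|u(t)\|_2^2+2\eps\int_0^t\|\nabla u\|_2^2\,\mathrm dt'=\|u(0)\|_2^2.
\end{equation}
One speaks of \emph{anomalous dissipation} if the second term does not tend to
zero with \(\eps\). For \(d=3\), both \eqref{eq:mass} and the scaling
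\(u\mapsto\lambda u(\lambda^2t,\lambda x)\) are those of the Navier--Stokes
system, and \eqref{eq:cgl} has been studied as a model for it
\cite{DGL,PS,DF,DS}.

The convergence theorems in \cite{Wu,BJ,Wang,MN,HW,CGZ,GXZ} concern
defocusing equations, data below the ground state, or times before blow-up.
Below the ground state, the 3D energy-critical NLS is now known to be globally
well-posed \cite{SZ}. Much less is known when the limit is singular. For the
mass-critical NLS, Tao \cite{Tao} introduced the continuation that deletes the
concentrated mass. He observed that viscous limits need not select it, and
suggested that they might do so for generic data. Fibich and Klein \cite{FK}
studied continuation by vanishing damping through asymptotics and numerics.
Ruffenach \cite{Ruf} recently observed anomalous dissipation numerically,
caused by a growing number of small collapses. We know of no earlier proof of
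anomalous dissipation for \eqref{eq:cgl}.
Table~\ref{tab} summarizes the comparison.

Our mechanism is a single collapse along a shrinking sphere. Such ring
solutions of NLS were predicted by Fibich, Gavish, and Wang \cite{FGW} and by
Holmer and Roudenko \cite{HR}. They were constructed by Merle, Rapha\"el, and
Szeftel \cite{MRS} at energy-subcritical exponents, and by Holmer, Perelman,
and Roudenko \cite{HPR} for the 3D cubic equation. These constructions run
backward from the singularity, so they give neither stability nor information
on the parabolic problem. Radial stability is seen numerically and is stated
as an open problem in \cite{MRS}; see also \cite{HPR}. It is known for the
standing rings of the quintic equation \cite{RS}, which follow a different,
log-log, law.

\begin{table}[ht]
\centering
\caption{The focusing inviscid limit and the NLS blow-up time \(T\).}
\label{tab}
\footnotesize
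\begin{tabular}{@{}llll@{}}
\toprule
Reference & Setting & Times & Conclusion\\
\midrule
\cite{CGZ} & energy-critical, below ground state & all & weak convergence\\
\cite{GXZ} & energy-critical, \(H^1\) data & \(t<T\) & strong convergence\\
\cite{Ruf} & numerical & beyond \(T\) & anomalous dissipation\\
Theorem~\ref{thm:4d} & energy-critical, one smooth datum & through \(T\)
 & total dissipation\\
Theorem~\ref{thm:3d} & 3D cubic, open set of radial data & all
 & dissipation, unique limit\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Main result}

We write \(v\) for a solution of \eqref{eq:cgl} with \(\eps=0\), and
\(u^\eps\) for a solution with \(\eps>0\). Their maximal \(H^1\) lifespans are
\([0,T)\) and \([0,T^\eps)\). Convergence of measures is tested against
bounded continuous functions.

\begin{theorem}[Total dissipation in the energy-critical case]\label{thm:4d}
Let \(d=4\). There are \(c>0\) and a radial \(v_0\in H^\infty(\R^4)\) for which
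\(T<\infty\) and the following holds. If \(u^\eps(0)=v_0\) and \(\eps\) is
small, then there is \(t_\eps<T^\eps\) such that
\[
 \|u^\eps(t_\eps)\|_2\le\eps^c,\qquad t_\eps\to T,\qquad
 2\eps|\nabla u^\eps|^2\mathbf 1_{t<t_\eps}\,\mathrm dx\,\mathrm dt
 \rightharpoonup\|v_0\|_2^2\,\delta_{(T,0)}
\]
as \(\eps\to0\). Any continuations with
\(\|u^\eps(t)\|_2\le\|u^\eps(t_\eps)\|_2\) for \(t>t_\eps\) converge in
\(L^2\) to \(v(t)\) for \(t<T\), and to zero for \(t>T\).
\end{theorem}

In three dimensions the phenomenon is stable. We first describe the limiting
equation.

\begin{theorem}[Stability of the collapsing ring]\label{thm:ring}
There is an open set \(\cO\subset H^1_{\rm rad}(\R^3)\), containing functions
in \(C_c^\infty\), with the following property. For \(v_0\in\cO\), the NLS
solution blows up at a finite time \(T\), and
\(\|\nabla v(t)\|_2\asymp(T-t)^{-2/3}\). There are
\(M_*\ge\frac9{10}\|v_0\|_2^2\), \(v_*\in H^{2/3}\), and functions
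\(\eta,\rho,\gamma\) of time such that, as \(t\uparrow T\),
\begin{gather*}
 v(t)-\eta e^{i\gamma}e^{-i\eta(|x|-\rho)/\sqrt3}
 \sech\bigl(\eta(|x|-\rho)\bigr)\to v_*\quad\text{in }L^2,\\
 8\pi\eta\rho^2\to M_*,\qquad
 \frac{\rho^3}{T-t}\to\frac{\sqrt3\,M_*}{4\pi}.
\end{gather*}
Moreover \(\|v_*\|_2^2=\|v_0\|_2^2-M_*\), and the NLS solution with datum
\(v_*\) is global.
\end{theorem}

Let \(v^\sharp\) equal \(v\) on \([0,T)\), and let it solve NLS on
\([T,\infty)\) with \(v^\sharp(T)=v_*\). For \(d=3\) and \(\eps>0\), a
\emph{Leray solution} is a distributional solution in
\(C_w([0,\infty);L^2)\cap L_t^2\dot H_x^1\) that satisfies \eqref{eq:mass},
with \(\le\), for all \(t\). See \cite{DGL,DS} for their theory. They are not
known to be unique.

\begin{theorem}[Inviscid limit for all time]\label{thm:3d}
Let \(d=3\), \(v_0\in\cO\), and \(u^\eps(0)\to v_0\) in \(H^1_{\rm rad}\).
\begin{enumerate}
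\item[(a)] For small \(\eps\), one has \(T^\eps<\infty\) and
\(\|\nabla u^\eps(t)\|_2\asymp\eps^{-5/4}(T^\eps-t)^{-1/4}\) for \(t\) near
\(T^\eps\). Also \(T^\eps\to T\).
\item[(b)] \(2\eps|\nabla u^\eps|^2\mathbf 1_{t<T^\eps}\,\mathrm dx\,\mathrm dt
\rightharpoonup M_*\delta_{(T,0)}\).
\item[(c)] Any Leray solutions with data \(u^\eps(0)\) converge to
\(v^\sharp\) in \(L^2\), uniformly on compact subsets of
\([0,\infty)\setminus\{T\}\).
\end{enumerate}
\end{theorem}

\begin{remark}
In both dimensions the mass is dissipated while \(u^\eps\) is still a strong
solution. For \(d=3\) and each small fixed \(\eps>0\), the proof also gives an
open set of radial \(H^1\) data that blow up at the self-similar rate. The
singular solutions found in \cite{PS}, and proved to exist with computer
assistance in \cite{DF}, are exactly self-similar and have infinite mass.

Our results use radial symmetry, the cubic power, and the absence of nonlinear
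damping. We do not obtain an open set of data for \(d=4\), and we do not treat
the 3D quintic equation.
\end{remark}

\subsection{Main ideas and analytic difficulties}

\emph{The viscous ring.}
The ring is a one-dimensional soliton of width \(\eta^{-1}\) on the sphere of
radius \(\rho\). Its mass \(\cM\) is proportional to \(\eta\rho^{d-1}\), and
\(b=(\eta\rho)^{-1}\) is small. To leading order,
\[
 \frac{\mathrm d\log\cM}{\mathrm d\log(1/\rho)}=-\frac{2\eps}{\sqrt3\,b}.
\]
While \(b\gg\eps\), the ring keeps its mass and \(b\) decreases. Once
\(b\asymp\eps\), it loses a fixed fraction of its mass each time the radius
halves. We must therefore follow it forward through a number of dyadic scales
that is unbounded as \(\eps\to0\). Our approximate ring is a viscous version
of the expansions in \cite{MRS,HPR}.

\smallskip
\noindent\emph{Removing the soliton potential.}
An energy estimate loses a constant factor on each scale, which is too much.
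We use instead that the linearization at the cubic soliton is reflectionless.
Its generalized eigenfunctions were given by Kaup \cite{Kaup}, and related
conjugation identities appear in \cite{CGNT,Martel}. We normalize the
resulting transformation to be the identity on the inner side of the ring, so
that it does not disturb the origin. The transformed remainder solves the free
\(d\)-dimensional equation up to terms of size \(b\).

\smallskip
\noindent\emph{Uniform stability.}
One scale lasts a rescaled time \(b^{-1}\), so terms of size \(b\) are
borderline. Those localized at the ring gain a power of \(b\) from a radial
Strichartz estimate. One term, caused by the changing phase shift across the
ring, is not localized. It is skew-adjoint, so it barely affects the
\(\dot H^1\) norm. It almost vanishes at frequency zero, so its effect on the
\(\dot H^{2/3}\) norm is controlled by the \(\dot H^1\) norm. A combination of
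the two norms therefore changes essentially by scaling alone; see
Proposition~\ref{prop:step}. For \(d=3\) this is a contraction. For \(d=4\) it
is a growth slow enough for an initial error of size \(\eps\) to remain small.

\section{Preliminaries and the approximate ring}\label{sec:prelim}

Put \(n=d-1\), \(r=|x|\), \(A=\eps+i\), \(F(u)=2i|u|^2u\), and
\((f,g)=\operatorname{Re}\int f\bar g\). Functions on \(\R^d\) are radial,
except for Leray solutions. Implicit constants do not depend on \(\eps\) or on
the parameters of the ring. The symbol \(O(b^\infty)\) means \(O_N(b^N)\) for
every \(N\), and \(\sS\) is the Schwartz space on \(\R\). We use the rescaled
norms
\[
 \|w\|_{k,\eta}=\|\eta^{-1}w(\cdot/\eta)\|_{H^k(\R^d)}
\]
and the radial Sobolev inequalities (see \cite{CO})
\begin{equation}\label{eq:radial}
 r^{n/2}|w|\lesssim\|w\|_{H^1},\qquad
 r^{d/2-2/3}|w|\lesssim\|w\|_{\dot H^{2/3}}.
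\end{equation}

\subsection{Uniform linear estimates}

The first assertion below is contained in \cite{GXZ}. We need a radial
supplement.

\begin{lemma}\label{lem:strichartz}
The homogeneous and retarded Strichartz estimates for \(e^{tA\Delta}\),
\(t\ge0\), hold uniformly in \(\eps\) for admissible pairs with time exponent
greater than \(2\). For radial functions and for their gradients, one may add
\(\|r^{n/2}\cdot\|_{L_t^4L_x^\infty}\) to the solution norms and
\(\|r^{-n/2}\cdot\|_{L_t^{4/3}L_x^1}\) to the forcing norms.
\end{lemma}

\begin{proof}
On spherical harmonics of degree \(l\in\{0,1\}\), the radial kernel of
\(e^{it\Delta}\) has modulus
\[
 C|t|^{-1}(rr')^{1-d/2}\bigl|J_{l+d/2-1}(rr'/2|t|)\bigr|
 \lesssim|t|^{-1/2}(rr')^{-n/2}.
\]
The \(TT^*\) argument gives the weighted homogeneous estimate and its dual.
The usual Strichartz estimates \cite{Caz} and the Christ--Kiselev lemma
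\cite{CK} then give the lemma for \(\eps=0\). For \(t\ge0\),
\[
 e^{tA\Delta}=\int_\R e^{i(1+\eps z)t\Delta}\frac{\mathrm dz}{\pi(1+z^2)}.
\]
Rescaling time multiplies the constant in an estimate from
\(L_t^{\tilde q'}\) to \(L_t^q\) by \(|1+\eps z|^{-1/q-1/\tilde q}\). Since
\(1/q+1/\tilde q<1\), the integral of this factor against the Poisson kernel
is bounded uniformly in \(\eps\). The homogeneous case is the same.
\end{proof}

The standard NLS arguments \cite{Caz} now apply to \eqref{eq:cgl}. It is
locally well-posed in \(H^1\), higher regularity persists, and a solution
extends as long as its \(L^{d+2}_{t,x}\) norm is finite. For \(d=3\),
\begin{equation}\label{eq:before}
 u^\eps(0)\to v_0\text{ in }H^1
 \quad\Longrightarrow\quad
 u^\eps\to v\text{ in }C([0,t'];H^1)\text{ for all }t'<T.
\end{equation}
Indeed, the contraction argument is uniform in \(\eps\) on time intervals
determined by the \(H^1\) norm. The linear solution operators converge
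strongly between Strichartz spaces, by density, so the fixed points converge.

\subsection{The ring profile}

For parameters \(p=(\eta,\rho,\beta,\gamma)\) with \(\eta,\rho>0\), put
\[
 b=\frac1{\eta\rho},\qquad \nu=\frac\eps b,\qquad y=\eta(r-\rho),\qquad
 Gf=G_pf=\eta e^{i\gamma-i\beta y}(1+by)^{-n/2}f(y).
\]
Note that \(1+by=r/\rho\). We call \(p\) \emph{admissible} if \(b\) is
sufficiently small, \(\nu\le3\), and \(|\beta-1/\sqrt3|\le1/10\). If \(f\) is
supported in \(by\ge-3/4\), then
\(\|Gf\|_{k,\eta}\asymp_kb^{-n/2}\|f\|_{H^k(\R)}\).

Along a \(C^1\) path \(p(t)\), set \(\mathrm ds=\eta^2\mathrm dt\) and
\[
 \omega_1=\frac{\eta_s}\eta,\quad \omega_2=\eta\rho_s+2\beta,\quad
 \omega_3=-\frac{(\beta\eta)_s}\eta,\quad
 \omega_4=\gamma_s+\beta\eta\rho_s+\beta^2-1.
\]
Then
\begin{equation}\label{eq:bs}
 \frac{\rho_s}\rho=b(\omega_2-2\beta),\qquad
 \frac{b_s}b=-\omega_1-\frac{\rho_s}\rho,\qquad
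 \beta_s=-\omega_3-\beta\omega_1.
\end{equation}
Since \(r^{n/2}\Delta r^{-n/2}=\partial_r^2-n(n-2)/(4r^2)\), the chain rule
gives
\begin{equation}\label{eq:frame}
 G^{-1}(\partial_t-A\Delta)G=\eta^2(\partial_s-L_0+E_0+E_1),
\end{equation}
where \(L_0=i(\partial_y^2-1)\) and
\begin{align*}
 E_0&=\omega_1(1+y\partial_y)-\omega_2\partial_y+i\omega_3y+i\omega_4
 +\tfrac n2b(\omega_2-2\beta)-\nu b(\partial_y-i\beta)^2,\\
 E_1&=\tfrac14An(n-2)b^2(1+by)^{-2}.
\end{align*}
Also \(G^{-1}F(Gf)=\eta^2(1+by)^{-n}F(f)\).

Let \(Q=\sech y\), so that \(L_0Q+F(Q)=0\). The linearized operator is
\[
 L=L_0+V,\qquad Vf=2iQ^2(2f+\bar f).
\]
It is real-linear and satisfies \((Lf,ig)=-(f,iLg)\). The functions
\[
 Z_1=Q+yQ',\qquad Z_2=-Q',\qquad Z_3=iyQ,\qquad Z_4=iQ
\]
obey \(LZ_1=2Z_4\), \(LZ_3=2Z_2\), and \(LZ_2=LZ_4=0\). The antisymmetric
matrix \((Z_j,iZ_k)\) is invertible: above the diagonal, its only nonzero
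entries are \((Z_1,iZ_4)=(Z_2,iZ_3)=-1\).

\begin{lemma}\label{lem:profile}
There are smooth functions \(P,\Psi,\widetilde Z_j\) with values in \(\sS\),
and \(\Omega=(\Omega_1,0,\Omega_3,0)\) with values in \(\R^4\), of the
variables \((b,\nu,\beta)\in[0,1]\times[0,4]\times[0,1]\), with the following
properties. The functions \(P,\Psi,\widetilde Z_j\) are supported in
\(|by|\le1/4\). At \(b=0\), one has \(P=Q\) and \(\widetilde Z_j=Z_j\), and
\(\Psi\) vanishes to infinite order. Moreover,
\begin{equation}\label{eq:Omega}
 \Omega_1=2b\bigl(n\beta-\nu(\beta^2+\tfrac13)\bigr)+O(b^2),\qquad
 \Omega_3=\tfrac23b(2\nu\beta-n)+O(b^2).
\end{equation}
Along any path, \(U=U_p=G_pP\) and \(\mu=\omega-\Omega\) satisfy
\begin{equation}\label{eq:U}
 (\partial_t-A\Delta)U-F(U)=\eta^2G\Bigl(\Psi+\sum_j\mu_j\widetilde Z_j\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
The left side of \eqref{eq:U} is \(\eta^2G\) applied to
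\[
 \frac{b_s}b(b\partial_b-\nu\partial_\nu)P+\beta_s\partial_\beta P
 +(E_0+E_1-L_0)P-(1+by)^{-n}F(P).
\]
By \eqref{eq:bs}, this expression is affine in \(\omega\). Let \(\Psi\) be its
value at \(\omega=\Omega\), and let \(\widetilde Z_j\) be the coefficient of
\(\omega_j\). If \(P=Q\) at \(b=0\), then \(\widetilde Z_j=Z_j\) there.

We first solve \(\Psi=0\) in formal series \(P=Q+\sum_{k\ge1}b^kP_k\) and
\(\Omega=\sum_{k\ge1}b^k\Omega^{(k)}\). At order \(b^k\) the equation reads
\[
 -LP_k+\Omega_1^{(k)}Z_1+\Omega_3^{(k)}Z_3=H_k,
\]
where \(H_k\in\sS\) is determined by lower orders and is polynomial in
\(\nu,\beta\). The operators \(-\partial_y^2+1-2Q^2\) and
\(-\partial_y^2+1-6Q^2\) have kernels spanned by \(Q\) and \(Q'\). Hence
\(L\sS\) consists of the \(H\in\sS\) with \((H,Q)=(H,iQ')=0\). Since
\((Z_1,Q)=1\) and \((Z_3,iQ')=-1\), the equation is solvable with
\[
 \Omega_1^{(k)}=(H_k,Q),\qquad \Omega_3^{(k)}=-(H_k,iQ').
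\]
Here \(H_1=n\beta Q+\nu(\partial_y-i\beta)^2Q-2inyQ^3\). The values
\(\int Q^2=2\), \(\int Q'^2=2/3\), and \(\int Q^4=4/3\) give
\eqref{eq:Omega}.

Sum both series by Borel's lemma, and multiply the first sum by a smooth
cutoff in \(by\) that is supported in \([-1/4,1/4]\) and equals one near zero.
This does not change the Taylor series in \(\sS\) at \(b=0\). Thus \(\Psi\) is
smooth and has zero Taylor series.
\end{proof}

\subsection{Modulation and the parameter dynamics}

Fix a smooth nondecreasing \(\chi_*\) that vanishes on \((-\infty,-1/2]\) and
equals one on \([-1/4,\infty)\). Put \(\chi=\chi_*(by)\) and
\(\hat\chi=\chi_*(by+1/4)\). A \emph{decomposition} of \(u\in H^1\) is a
representation
\begin{equation}\label{eq:decomp}
 u=U_p+w,\qquad w=G_pf,\qquad (\chi f,iZ_j)=0\quad(1\le j\le4).
\end{equation}
The amplitude of the remainder is
\begin{equation}\label{eq:a}
 a=\eta^{-1}\|w\|_{L^\infty(r\ge\rho/4)}\lesssim b^{n/2}\|w\|_{1,\eta},
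\end{equation}
where we used \eqref{eq:radial}. Note that
\(|\hat\chi f|\lesssim a\jy^{n/2}\).

Suppose that \(p'\) is admissible and \(u-U_{p'}\) has small amplitude \(a'\).
Use \((\log\eta,\eta'\rho,\beta,\gamma)\) as coordinates near \(p'\). Up to an
invertible change of basis, the Jacobian of the conditions in
\eqref{eq:decomp} is \((Z_j,iZ_k)+O(b+a')\), and their second derivatives are
bounded. The implicit function theorem gives a locally unique decomposition,
with \(p-p'=O(a')\) in these coordinates. It is continuous in \((u,\eps)\),
and \(p\) is \(C^1\) along solutions.

For use in Section~\ref{sec:4d}, we allow a forcing:
\begin{equation}\label{eq:forced}
 \partial_tu=A\Delta u+F(u)+h,\qquad S:=\eta^{-2}h-G\Psi.
\end{equation}
By \eqref{eq:frame} and \eqref{eq:U},
\begin{equation}\label{eq:f}
 (\partial_s-L_0+E_0+E_1)f=V\chi f+H+G^{-1}\bigl(\eta^{-2}F(w)+S\bigr),
\end{equation}
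where
\[
 H=-\sum_j\mu_j\widetilde Z_j+V_1f+V_2\bar f
 +2i(1+by)^{-n}(2P|f|^2+\bar Pf^2).
\]
The functions \(V_1,V_2\) are \(O(b)\) in \(\sS\) and are supported in
\(by\ge-1/2\).

\begin{lemma}\label{lem:mod}
If \(p\) is admissible, \(a\le b\), and \(\|S\|_{0,\eta}\le b\), then
\begin{equation}\label{eq:mod}
 |\mu|\lesssim ba+b^{n/2}\|S\|_{0,\eta}\lesssim b^2.
\end{equation}
\end{lemma}

\begin{proof}
Differentiate \((f,i\chi Z_k)=0\), insert \eqref{eq:f}, and move all
derivatives onto \(\chi Z_k\). The terms containing \(L_0\) and \(V\) give
\(-(\chi f,iLZ_k)+O(ba)\). The scalar product vanishes by \eqref{eq:decomp}.
The terms \(\mu_j\widetilde Z_j\) give an invertible matrix applied to
\(\mu\). All other terms are
\(O\bigl((b+|\mu|)a+a^2+b^{n/2}\|S\|_{0,\eta}\bigr)\).
\end{proof}

Define
\[
 \kappa=\frac{2\nu}{\sqrt3},\qquad \zeta=\beta^2-\frac13,\qquad
 \cM=2|\mathbb S^n|\,\eta\rho^n,\qquad \ell=-\log\rho.
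\]
Let \(b_0\) be a small absolute constant, and assume \(\eps\le b_0/3\) from
now on. We call \(p\) \emph{trapped} if
\begin{equation}\label{eq:trapped}
 b\le b_0,\qquad \kappa\le n-\tfrac12,\qquad |\zeta|\le b^{3/4},\qquad\beta>0.
\end{equation}
A trapped \(p\) is admissible. In particular \(b\ge\eps/3\).

\begin{lemma}\label{lem:ode}
A path with \(|\mu|\lesssim b^2\) that starts trapped remains trapped. With
primes denoting derivatives in \(\ell\),
\begin{equation}\label{eq:ode}
\begin{aligned}
 (\log\eta)'&=n-\kappa+O(b^{3/4}),&
 (\log b)'&=-(n-1-\kappa)+O(b^{3/4}),\\
 (\log\cM)'&=-\kappa+O(b^{3/4}),&
 \zeta'&=-(2n-\kappa)\zeta+O(b),\\
 \frac{\mathrm dt}{\mathrm d\ell}
 &=\frac{\sqrt3\,\rho}{2\eta}\bigl(1+O(b^{3/4})\bigr).
\end{aligned}
\end{equation}
For \(\ell_2\ge\ell_1\),
\begin{equation}\label{eq:bdecay}
 b(\ell_2)\le\max\bigl\{b(\ell_1)e^{-(\ell_2-\ell_1)/2},\,3\eps\bigr\}.
\end{equation}
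\end{lemma}

\begin{proof}
From \eqref{eq:bs} and \eqref{eq:Omega},
\[
 \ell_s=2b\beta+O(b^3),\qquad \beta_s=-2b\zeta(n-\nu\beta)+O(b^2).
\]
Together with \(\omega_1=\Omega_1+O(b^2)\), these give \eqref{eq:ode} in the
trapped region. If \(b\ge3\eps\), then \(\kappa<2/5\) and
\((\log b)'\le-1/2\). This proves \eqref{eq:bdecay} and excludes an exit
through \(b=b_0\). If \(\kappa=n-1/2\), then \(b\) increases, so \(\kappa\)
decreases. If \(|\zeta|=b^{3/4}\), then
\[
 \bigl(\log(|\zeta|b^{-3/4})\bigr)'=-\tfrac14(5n+3-\kappa)+O(b^{1/4})<0.
 \qedhere
\]
\end{proof}

\section{Removing the soliton potential}\label{sec:transform}

\subsection{The transformation on the line}

Put \(D=-i\partial_y\), \(\theta=(1+\tanh y)/2\), and
\[
 \alpha(\xi)=\Bigl(\frac{1+i\xi}{1-i\xi}\Bigr)^2=e^{4i\arctan\xi}.
\]
Define real-linear operators \(K\), \(\cT=I+K\), and \(\cW\) by
\begin{align}
 Kf&=(\alpha(D)-1)\theta f+(1-\partial_y)^{-2}\bigl(Q^2(\bar f-f)\bigr),
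 \label{eq:K}\\
 \cW g&=g+\theta(\alpha(D)^{-1}-1)g-Q^2(1+\partial_y)^{-2}(g+\bar g).
 \label{eq:W}
\end{align}

\begin{lemma}\label{lem:line}
One has \([L_0,K]=V+KV\). If \(f\in L^2(\R)\) and \((f,iZ_j)=0\) for all
\(j\), then \(f=\cW\cT f\).
\end{lemma}

\begin{proof}
Let \(\tau=\tanh y\), \(B=\partial_y^2-2\tau\partial_y+\tau^2\), and
\(J=\partial_y^2-1\). Using \(\tau'=Q^2=1-\tau^2\) and \(Q'=-\tau Q\), one
checks the operator identities
\begin{gather*}
 (J+4Q^2)B-2Q^4=BJ,\qquad 2Q^2B=(J+4Q^2)Q^2+Q^2J,\\
 B^*Q^2=Q^2B,\qquad B^*B=J^2+Q^4.
\end{gather*}
Set \(\cB g=Bg-Q^2\bar g\) and \(\cB^\dagger f=B^*f+Q^2\bar f\), so that
\((\cB g,if)=(g,i\cB^\dagger f)\). The first line of identities says
\(L\cB=\cB L_0\), whence \(\cB^\dagger L=L_0\cB^\dagger\). The second says
\(\cB^\dagger\cB=J^2\). Since
\[
 B=(1+\partial_y)^2-4\theta(1+\partial_y)+4\theta-Q^2,
\]
we have \(\cT=(1-\partial_y)^{-2}\cB^\dagger\) and
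\(\cW=\cB(1+\partial_y)^{-2}\). Therefore \(\cT\cW=I\) and
\(\cT L=L_0\cT\). The latter identity is the first claim.

Since \(L^2Z_j=0\) and \(L_0\) is injective on \(\sS\), we have
\(\cB^\dagger Z_j=0\). The equation \(\cB^\dagger f=0\) is a pair of real
second-order ODEs, so the \(Z_j\) span its solutions. Thus \(f-\cW\cT f\),
which is annihilated by \(\cT\), is a combination of the \(Z_j\). Both \(f\)
and the range of \(\cW\) are orthogonal to every \(iZ_k\). Hence this
combination is zero.
\end{proof}

A \emph{rational multiplier} is an operator \(m(D)\), where \(m\) is rational,
bounded on \(\R\), and has poles only at \(\pm i\). It is a constant plus a
convolution with an exponentially decaying kernel. It is therefore bounded on
\(H^k\) and \(L^\infty\) with any weight \(\jy^j\langle by\rangle^l\),
uniformly in \(b\le1\). If \(m\) vanishes to order \(j\) at infinity, then
\(m(D)\) gains \(j\) derivatives in these spaces. In particular, \(K\) gains
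one derivative.

We write \(\Loc(\delta)\) for a real-linear operator \(\Gamma\) such that
\(\jy^N\Gamma\jy^N\) has norm \(O_{k,N}(\delta)\) on \(H^k\) and on
\(L^\infty\), for all \(k,N\). We use two rules.
\begin{enumerate}
\item[(L1)] Consider a product of rational multipliers, conjugations, and
differential operators whose coefficients grow at most polynomially, with all
derivatives. If its total order is at most zero and one factor has Schwartz
coefficients, then it is \(\Loc(1)\).
\item[(L2)] Suppose that \(\psi\) and its derivatives are bounded and decay
rapidly as \(y\to+\infty\). Then \(\psi\,m(D)\theta=\Loc(1)\). If \(\psi\) is
supported in \(by\le-1/4\), this operator is \(\Loc(b^\infty)\).
\end{enumerate}
The first rule follows from weighted boundedness. The second follows from the
kernel bound and
\(\jy+\langle y'\rangle\lesssim
\langle y_+\rangle\langle y-y'\rangle\langle y'_-\rangle\).

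\subsection{The transformed remainder}

Given a decomposition \eqref{eq:decomp} with admissible \(p\), define
\[
 \cT_p=I+G\chi K\chi G^{-1},\qquad \phi=\cT_pw=Gg,\qquad g=f+\chi K\chi f.
\]
Then \(\phi=w\) for \(r\le\rho/2\). The operator \(\cT_p\) is bounded in each
norm \(\|\cdot\|_{k,\eta}\).

\begin{lemma}\label{lem:inverse}
Rescale so that \(\eta=1\), and put
\(\fa(r)=r^{2/3-d/2}\|\phi\|_{\dot H^{2/3}}\). Then
\begin{gather}
 |w|+|\phi|+|\nabla(w-\phi)|\lesssim\fa(r),\label{eq:pointwise}\\
 \|w-\alpha(\beta)^{-1}\phi\|_{H^1}
 \lesssim b^{-2/3}\|\phi\|_{\dot H^{2/3}}+\|\nabla\phi\|_2.\label{eq:phase}
\end{gather}
Also \(\|w\|_{H^k}\asymp_k\|\phi\|_{H^k}\) if \(w\in H^k\) and \(b\) is small
in terms of \(k\).
\end{lemma}

\begin{proof}
We have \(\cT\chi f=\chi g+(1-\chi^2)K\chi f\). By Lemma~\ref{lem:line} and
the two rules,
\begin{equation}\label{eq:inv}
 \chi f=\cW\chi g+\Loc(b^\infty)\chi f.
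\end{equation}
The last term can be absorbed in \(H^k\), and in \(L^\infty\) with weight
\(\langle by\rangle^{-1/6}\). Thus \(\chi g\) controls \(\chi f\) in these
norms. Since \(f=g-\chi K\chi f\), we obtain the equivalence of the \(H^k\)
norms. By \eqref{eq:radial}, \(|\phi|\lesssim\fa\), so
\(|\chi g|\lesssim\fa(\rho)\langle by\rangle^{1/6}\). The same bound follows
for \(\chi f\), \(K\chi f\), and \(\partial_yK\chi f\). This is
\eqref{eq:pointwise}.

On \(r\le\rho\), estimate \eqref{eq:phase} follows from \eqref{eq:pointwise},
because \(\|\fa\|_{L^2(r\le\rho)}\asymp b^{-2/3}\|\phi\|_{\dot H^{2/3}}\). On
\(r\ge\rho\), equations \eqref{eq:W} and \eqref{eq:inv} show that
\(f-\alpha(\beta)^{-1}g\) equals
\[
 \theta\bigl(\alpha(D)^{-1}-\alpha(\beta)^{-1}\bigr)\chi g
 +(1-\theta)(1-\alpha(\beta)^{-1})g+\Loc(1)\chi g+\Loc(1)\chi f.
\]
By \eqref{eq:pointwise}, the last three terms contribute
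\(O(b^{-n/2}\fa(\rho)+\|\nabla\phi\|_2)\), and
\(b^{-n/2}\fa(\rho)=b^{-1/6}\|\phi\|_{\dot H^{2/3}}\). The multiplier in the
first term is \(D-\beta\) times a rational multiplier that gains a derivative.
For any \(\eta\),
\begin{equation}\label{eq:lab}
 G(D-\beta)G^{-1}=-i\eta^{-1}\Bigl(\partial_r+\frac n{2r}\Bigr).
\end{equation}
Hardy's inequality therefore bounds the first contribution by
\(C\|\nabla\phi\|_2\).
\end{proof}

\begin{proposition}\label{prop:equation}
Under the hypotheses of Lemma~\ref{lem:mod},
\begin{equation}\label{eq:phi}
 (\partial_t-A\Delta)\phi
 =\eta^2\bigl(\Theta\phi+GE_{\rm loc}+GE_{\rm ext}+\cT_pS\bigr)+\cT_pF(w).
\end{equation}
Here \(E_{\rm ext}=\chi[E_1,K]\chi f\) and
\begin{equation}\label{eq:Theta}
 \Theta=-iG\vartheta q(D)\vartheta G^{-1},\qquad \vartheta=\theta\chi,\qquad
 q(\xi)=\frac{4(\omega_1\xi+\omega_3)}{1+\xi^2}.
\end{equation}
The function \(E_{\rm loc}\) is supported in \(by\ge-1/2\), and for all
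\(k,N\),
\begin{equation}\label{eq:Eloc}
 \|\jy^NE_{\rm loc}\|_{H^k}\lesssim_{k,N}b\|\jy^{-N}\hat\chi f\|_{H^k}+|\mu|.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:Omega} and \eqref{eq:mod}, \(|\omega|\lesssim b\). Put
\(\cD=\partial_s-L_0+E_0\), and write \eqref{eq:f} as
\((\cD+E_1)f=V\chi f+H'\). Using \([L_0,K]=V+KV\), we compute
\begin{align*}
 (\cD+E_1)g={}&(I+\chi K\chi)H'+\chi[E_0,K]\chi f+E_{\rm ext}\\
 &+(1-\chi)V\chi f+\chi K(\chi-1)V\chi f
 +\chi K[\cD,\chi]f+[\cD,\chi]K\chi f.
\end{align*}
The operator \([\cD,\chi]\) has order one, and its coefficients are bounded
and supported in \(-1/2\le by\le-1/4\). By (L1) and (L2), the second line is
\(\Loc(b^\infty)\hat\chi f\). The function \((I+\chi K\chi)H\) satisfies the
bound in \eqref{eq:Eloc}. For its quadratic part, use the tame product estimate
and \(|\hat\chi f|\lesssim b\jy^{n/2}\). The rest of \(H'\) gives the last two
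terms of \eqref{eq:phi}.

It remains to compute \([E_0,K]\). The second term in \eqref{eq:K} has order
\(-2\), so its commutator with \(E_0\) is \(\Loc(b)\) by (L1). The operator
\([E_0,\theta]\) has order one and Schwartz coefficients, so
\((\alpha(D)-1)[E_0,\theta]=\Loc(b)\) as well. Finally,
\[
 [E_0,\alpha(D)]=[\omega_1y\partial_y+i\omega_3y,\alpha(D)]
 =-(\omega_1D+\omega_3)\alpha'(D)=-iq(D)\alpha(D).
\]
By (L2), it follows that
\[
 \chi[E_0,K]\chi f=-i\vartheta q(D)\alpha(D)\theta\chi f+\Loc(b)\chi f.
\]
The same rules give
\[
 \vartheta g=\theta\chi f+\theta\chi^2K\chi f
 =\alpha(D)\theta\chi f+\Loc(1)\chi f.
\]
Hence \(\chi[E_0,K]\chi f=-i\vartheta q(D)\vartheta g+\Loc(b)\chi f\).
\end{proof}

The next consequence loses a constant factor on each scale. It is used only in
Section~\ref{sec:4d}.

\begin{corollary}\label{cor:crude}
Let \(k\ge3\), and let \(p\) be admissible with \(b\) small in terms of \(k\).
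If \(\|w\|_{k,\eta}\le b^2\) and \(\|S\|_{k,\eta}\le b\), then
\[
 |\mu|+\partial_s\|\phi\|_{k,\eta}
 \le C_k\bigl(b\|\phi\|_{k,\eta}+\|S\|_{k,\eta}\bigr),
\]
and the same bound holds for \(|\mu|\) alone. If \(\eps=0\), it also holds for
\(-\partial_s\|\phi\|_{k,\eta}\).
\end{corollary}

\begin{proof}
By \eqref{eq:a} and \eqref{eq:mod}, the right side bounds \(b^{-n/2}|\mu|\).
Since \(H^k\) is an algebra, it then bounds the norm of \(\eta^{-2}\) times the
right side of \eqref{eq:phi}. The variation of \(\eta\) in the norm contributes
\(O(b\|\phi\|_{k,\eta})\). The semigroup \(e^{tA\Delta}\) is a contraction in
this norm, and it is unitary if \(\eps=0\).
\end{proof}

\section{Uniform stability estimates}\label{sec:stability}

In this section \(h=0\), so that \(S=O(b^\infty)\). For a constant
\(\Lambda\ge1\) to be chosen, define the scale-invariant quantity
\[
 \cN=\eta^{d/2-5/3}\|\phi\|_{\dot H^{2/3}}
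 +\Lambda\eta^{d/2-2}\|\nabla\phi\|_2.
\]

\subsection{The estimate on one scale}

\begin{proposition}\label{prop:step}
One can choose \(\Lambda\) and \(b_0\) so that the following holds for
\(0\le\eps\le b_0/3\). Suppose that an \(H^1\) solution of \eqref{eq:cgl} has
a decomposition at time \(t_0\) with \(p\) trapped and \(\cN\le b^{1/5}\).
Then the solution and its decomposition persist until a time \(t_1\) with
\(\eta(t_1)=2\eta(t_0)\). On \([t_0,t_1]\), the parameters are trapped,
\(|\mu|\lesssim b^2\), and \(\cN\lesssim\cN(t_0)+b^{10}\). For every \(N\),
\begin{equation}\label{eq:step}
 \cN(t_1)\le2^{d/2-5/3}\bigl(1+Cb(t_0)^{1/24}\bigr)\cN(t_0)+C_Nb(t_0)^N.
\end{equation}
\end{proposition}

\begin{proof}
Rescale so that \(\eta(t_0)=1\), and put \(R=1/b(t_0)\). Write
\(X(t)=\|\phi(t)\|_{\dot H^{2/3}}\) and \(Y(t)=\|\nabla\phi(t)\|_2\). On an
interval \(I=[t_0,t']\), put
\[
 \Sigma=\sum_{j\in\{2/3,\,1\}}
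 \bigl\||\nabla|^j\phi\bigr\|_{L_t^\infty L_x^2\cap L_{t,x}^{2(d+2)/d}}
 +\|r^{n/2}\nabla\phi\|_{L_t^4L_x^\infty}.
\]
This is finite and continuous in \(t'\), by the local theory, \eqref{eq:phi},
and Lemma~\ref{lem:strichartz}. We make the bootstrap assumptions
\begin{equation}\label{eq:boot}
 \eta\le2,\qquad \Sigma\le R^{-2/11}.
\end{equation}
As long as \(b\asymp R^{-1}\), estimate \eqref{eq:pointwise} gives
\[
 a\lesssim\fa(R)\le R^{-5/6}\Sigma\ll R^{-1}.
\]
Thus the decomposition persists, and Lemmas~\ref{lem:mod} and \ref{lem:ode}
apply. Since \((\log\eta)'\ge1/3\), they show in turn that
\[
 1\le\eta\le2,\qquad \rho\asymp b^{-1}\asymp R,\qquad |I|\lesssim R.
\]
Until \(\Lambda\) is chosen in Step 3, constants do not depend on it. For
sources near the ring we use the norm
\[
 \|H\|_*=\bigl\|r^{-n/2}(|H|+|\nabla H|)\bigr\|_{L_t^{4/3}L_x^1}.
\]
By Lemma~\ref{lem:strichartz}, at the levels of \(L^2\) and \(\dot H^1\), such
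a source contributes \(O(\|H\|_*)\) to \(\Sigma\).

\medskip
\noindent\emph{Step 1: all terms except \(\Theta\phi\).}
By \eqref{eq:pointwise},
\[
 R^{n/2}\bigl(a+\|\jy^{-4}\hat\chi f\|_{H^1}\bigr)
 \lesssim R^{1/6}X+\|r^{n/2}\nabla\phi\|_\infty.
\]
Hence \eqref{eq:mod}, \eqref{eq:Eloc}, and H\"older's inequality in time give
\begin{equation}\label{eq:locbound}
 \|GE_{\rm loc}\|_*
 \lesssim R^{-1}\bigl(R^{3/4+1/6}+R^{1/2}\bigr)\Sigma+O(b^\infty)
 \lesssim R^{-1/12}\Sigma+O(b^\infty).
\end{equation}

The functions \(GE_{\rm ext}\) and \(\cT_pF(w)-F(\phi)\) are supported in
\(r\ge\rho/2\). By \eqref{eq:pointwise} and the weighted bounds for \(K\),
they and their gradients are
\(O\bigl(r^{-2}\fa+\fa^3+\fa^2|\nabla\phi|\bigr)\). Since
\(\fa(R)\le R^{-1}\), their \(H^1\) norms are \(O(R^{-4/3}\Sigma)\). Their
\(L_t^1H_x^1\) norms are therefore \(O(R^{-1/3}\Sigma)\). The term \(\cT_pS\)
is \(O(b^\infty)\) in \(L_t^1H_x^1\).

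For \(d=4\), Sobolev embedding gives
\(\|\phi\|_{L^6_{t,x}}\lesssim\|\nabla\phi\|_{L_t^6L_x^{12/5}}\lesssim\Sigma\).
For \(d=3\),
\[
 \|\phi\|_{L^5_{t,x}}
 \lesssim|I|^{1/12}\bigl\||\nabla|^{2/3}\phi\bigr\|_{L_t^{60/7}L_x^{45/19}}
 \lesssim R^{1/12}\Sigma.
\]
By the fractional Leibniz rule and \eqref{eq:boot}, for \(j=2/3\) and \(j=1\),
\[
 \bigl\||\nabla|^jF(\phi)\bigr\|_{L_{t,x}^{2(d+2)/(d+4)}}
 \lesssim\|\phi\|_{L_{t,x}^{d+2}}^2\Sigma\lesssim R^{-1/12}\Sigma.
\]
Thus every term considered in this step has size
\(O(R^{-1/12}\Sigma)+O(b^\infty)\) in an allowed forcing norm.

\medskip
\noindent\emph{Step 2: the term \(\Theta\phi\).}
We estimate this term in two ways. First, \(q\) is real, so \(\Theta\) is
skew-adjoint on \(L^2(r^n\mathrm dr)\). In the commutator
\([\partial_r,\Theta]\), the derivative falls on \(\vartheta\) or on
\(r^{\pm n/2}\). Since \(\partial_y\vartheta\) is bounded in \(\sS\),
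\[
 \bigl|[\partial_r,\Theta]\phi\bigr|
 \lesssim b\bigl(\jy^{-4}+r^{-1}\bigr)\fa(r)\mathbf 1_{r\ge\rho/2}.
\]
Consequently
\[
 |(\nabla\Theta\phi,\nabla\phi)|
 \lesssim R^{-5/6}X\|r^{n/2}\nabla\phi\|_\infty+R^{-4/3}XY.
\]
The time integral of the right side is \(O(R^{-1/12}\Sigma^2)\). The energy
inequality for \(\nabla\phi\) in \eqref{eq:phi}, together with Step 1, now
gives
\begin{equation}\label{eq:Y}
 \sup_IY\le Y(t_0)+CR^{-1/24}\Sigma+O(b^\infty).
\end{equation}

Second, write \(q(\xi)=q(\beta)+(\xi-\beta)\tilde q(\xi)\). The rational
multiplier \(\tilde q(D)\) has size \(O(b)\) and gains a derivative. By
\eqref{eq:bs}, \eqref{eq:trapped}, and \eqref{eq:ode},
\[
 q(\beta)=-\frac{4\beta_s}{1+\beta^2}=O(b^{7/4}).
\]
Using \eqref{eq:lab}, we obtain
\[
 \Theta\phi=-iq(\beta)\vartheta^2\phi
 -\eta^{-1}G\vartheta\tilde q(D)G^{-1}
 \Bigl(\vartheta\partial_r\phi+\frac n{2r}\vartheta\phi
 +(\partial_r\vartheta)\phi\Bigr).
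\]
By \eqref{eq:pointwise},
\(\|(1-\vartheta^2)\phi\|_{H^1}\lesssim R^{2/3}X+Y\). Hence the first term has
norm
\[
 O(R^{1-7/4+2/3}\Sigma)=O(R^{-1/12}\Sigma)
 \quad\text{in }L_t^1(\dot H^{2/3}\cap\dot H^1).
\]
The term containing \(\partial_r\vartheta\) is localized. As in
\eqref{eq:locbound}, its \(\|\cdot\|_*\) norm is \(O(R^{-1/12}\Sigma)\). By
Hardy's inequality, the other two terms are \(O(bY)\) in \(H^1\), and hence
\(O(\sup_IY)\) in \(L_t^1H_x^1\).

\medskip
\noindent\emph{Step 3: conclusion.}
Lemma~\ref{lem:strichartz} and the preceding bounds give
\begin{align*}
 \Sigma&\lesssim X(t_0)+\sup_IY+R^{-1/12}\Sigma+O(b^\infty),\\
 \sup_IX&\le X(t_0)+C_1\sup_IY+CR^{-1/12}\Sigma+O(b^\infty),
\end{align*}
with an absolute constant \(C_1\ge1\). In the second line we used that
\(e^{tA\Delta}\) is a contraction on \(\dot H^{2/3}\). By \eqref{eq:Y},
\[
 \Sigma\lesssim X(t_0)+Y(t_0)+O(b^\infty)\lesssim R^{-1/5}.
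\]
This improves \eqref{eq:boot}. With \eqref{eq:pointwise}, it also bounds \(u\)
in \(L^{d+2}_{t,x}\). The solution therefore continues until \(\eta=2\). At
that time,
\begin{align*}
 2^{5/3-d/2}\cN(t_1)&=X(t_1)+2^{-1/3}\Lambda Y(t_1)\\
 &\le X(t_0)+(C_1+2^{-1/3}\Lambda)Y(t_0)+C\Lambda R^{-1/24}\Sigma+O(b^\infty).
\end{align*}
Choose \(\Lambda=5C_1\). Then \(C_1+2^{-1/3}\Lambda\le\Lambda\), which proves
\eqref{eq:step}.
\end{proof}

\subsection{The mass balance}

We say that \(u\) is in the \emph{ring regime} on an interval if that interval
is covered by consecutive applications of Proposition~\ref{prop:step}. In this
regime \(\cN\lesssim b^{1/5}\).

\begin{proposition}\label{prop:balance}
In the ring regime,
\begin{gather}
 \|\nabla u\|_2^2=\tfrac23\eta^2\cM\bigl(1+O(b^{1/2})\bigr),\label{eq:grad}\\
 \|w-\alpha(\beta)^{-1}\phi\|_2+\eta^{-1}\|\nabla w\|_2
 \lesssim b^{1/2}\cM^{1/2}.\label{eq:wsmall}
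\end{gather}
For times \(t'<t''\) in this regime,
\begin{gather}
 t''-t'\lesssim\rho(t')/\eta(t'),\label{eq:time}\\
 \Bigl|\bigl[\|u\|_2^2-\cM\bigr]_{t'}^{t''}\Bigr|
 \lesssim b(t')^{1/2}\cM(t'),\label{eq:balance}\\
 \eps\int_{t'}^{t''}\!\!\int_{r\ge2\rho(t')}|\nabla u|^2
 \lesssim\bigl(b(t')+\eps\bigr)\|u(t')\|_2^2.\label{eq:outside}
\end{gather}
\end{proposition}

\begin{proof}
Since \(P=Q+O(b)\) in \(\sS\),
\[
 \|U\|_2^2=\cM(1+O(b)),\qquad
 \|\nabla U\|_2^2=\eta^2\cM\bigl(\tfrac13+\beta^2+O(b)\bigr).
\]
When \(\eta=1\), one has \(\cM^{1/2}\asymp b^{-n/2}\ge b^{-1}\), and the right
side of \eqref{eq:phase} is \(O(b^{-7/15})\). This proves \eqref{eq:wsmall}
and \eqref{eq:grad}. Estimate \eqref{eq:time} follows from \eqref{eq:ode},
because \((\log(\rho/\eta))'\le-1\).

By \eqref{eq:mass}, \eqref{eq:ode}, and \eqref{eq:grad}, the derivatives of
\(\|u\|_2^2\) and \(\cM\) in \(\ell\) both equal
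\(-\kappa\cM+O(b^{1/2}\cM)\). Moreover,
\[
 \bigl(\log(b^{1/2}\cM)\bigr)'=-\tfrac12(n-1+\kappa)+O(b^{3/4})\le-\tfrac13.
\]
Integration gives \eqref{eq:balance}. Finally, \(u=w\) in the region of
\eqref{eq:outside}, and \(\|\nabla w\|_2^2\lesssim b\|\nabla u\|_2^2\). Now use
\eqref{eq:bdecay} and \eqref{eq:mass}.
\end{proof}

\section{The three-dimensional limit}\label{sec:3d}

Let \(d=3\). Define \(\cO\) as the set of functions in \(H^1_{\rm rad}\) that
have a decomposition, at \(\eps=0\), with \(\beta>0\) and
\begin{equation}\label{eq:O}
 b<b_0,\qquad |\zeta|<b^{3/4},\qquad \|w\|_{1,\eta}<b.
\end{equation}
This set is open, by the continuity of the decomposition. It contains the
functions \(U_p\in C_c^\infty\) with \(\beta=1/\sqrt3\) and \(b<b_0\).

Fix \(v_0\in\cO\), and rescale so that its parameter \(\eta\) equals one. If
\(u^\eps(0)\to v_0\) in \(H^1\), then for small \(\eps\) the datum
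\(u^\eps(0)\) has a trapped decomposition satisfying \eqref{eq:O}. In
particular \(\cN(0)\lesssim b(0)\).

\subsection{Iteration and blow-up}\label{subsec:iteration}

This subsection applies to both \(v\) and \(u^\eps\). Let \(t_j\) be the time
at which \(\eta=2^j\eta(0)\), and use a subscript \(j\) for values at \(t_j\).
By \eqref{eq:ode},
\[
 \frac{\mathrm d\log b}{\mathrm d\log\eta}
 =\frac1{(\log\eta)'}-1\ge-\frac12-O(b^{3/4}),
\]
so \(b_{j+1}^{1/5}\ge2^{-1/9}b_j^{1/5}\). By \eqref{eq:step},
\[
 \cN_{j+1}\le2^{-1/7}\cN_j+Cb_j^{10}.
\]
Thus the hypothesis \(\cN_j\le b_j^{1/5}\) holds for all \(j\), by induction.
By \eqref{eq:time}, the times \(t_j\) have a finite limit. By \eqref{eq:grad},
\begin{equation}\label{eq:3dsize}
 \|\nabla u\|_2^2\asymp\eta b^{-2}\to\infty,\qquad
 \cM=8\pi\eta^{-1}b^{-2}.
\end{equation}
The limit is therefore the blow-up time, and the solution is in the ring regime
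on its whole lifespan. By \eqref{eq:ode}, the time remaining until blow-up is
comparable to \(\rho/\eta\).

We also need a bound on \(\phi\) in the original variables. For \(\eps>0\), let
\(t_\eps\) be the first \(t_j\) with \(\eta_j\ge\eps^{-8}\). Estimate
\eqref{eq:step} gives
\[
 \eta_{j+1}^{1/6}\cN_{j+1}
 \le(1+Cb_j^{1/24})\eta_j^{1/6}\cN_j+C\eta_j^{1/6}b_j^{10}.
\]
By \eqref{eq:ode} and \eqref{eq:bdecay},
\(b_j\le\max\{2^{-j/6}b(0),3\eps\}\). There are \(O(|\log\eps|)\) steps before
\(t_\eps\). For small \(\eps\), the sum of the \(b_j^{1/24}\) over these steps
is thus bounded, and the sum of the \(\eta_j^{1/6}b_j^{10}\) is \(O(b(0))\).
Hence \(\|\phi\|_{\dot H^{2/3}}\lesssim b(0)\). By \eqref{eq:mass} and
\eqref{eq:balance},
\(\|\phi\|_2\lesssim\|u\|_2+\|U\|_2\lesssim b(0)^{-1}\). Interpolation and
\eqref{eq:pointwise} give
\begin{equation}\label{eq:physical}
 \|\phi\|_{H^{2/3}}\lesssim b(0)^{-1},\qquad
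 \|\phi\|_{\dot H^{1/2}}\lesssim b(0)^{1/2},\qquad
 |w|\lesssim r^{-5/6}.
\end{equation}
These bounds hold on \([0,t_\eps]\) for small \(\eps>0\), and on \([0,T)\) for
\(\eps=0\). From now on constants may depend on \(v_0\).

\subsection{Stability of the collapsing ring}

\begin{proof}[Proof of Theorem~\ref{thm:ring}]
For \(\eps=0\), one has \(\kappa=0\), and \(b\) decays exponentially in
\(\ell\). By \eqref{eq:ode}, \(\cM=8\pi\eta\rho^2\) tends to a limit
\(M_*>0\), and \(\beta\to1/\sqrt3\). Also
\[
 \frac{\mathrm d}{\mathrm dt}\rho^3=-2\sqrt3\,\eta\rho^2(1+o(1))
 \to-\frac{\sqrt3\,M_*}{4\pi}.
\]
With \eqref{eq:grad}, this gives the stated rates. By \eqref{eq:O} and
\eqref{eq:balance}, \(M_*=\|v_0\|_2^2(1+O(b_0^{1/2}))\), with an absolute
constant.

Let \(\psi\) be smooth, equal to zero near the origin and to one near infinity.
For \(t\) near \(T\), one has \(v=w\) on its support, so \(v\) is bounded
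there by \eqref{eq:physical}. Therefore
\[
 \|(\partial_t-i\Delta)(\psi v)\|_2\lesssim_\psi1+\|\nabla v\|_2
 \lesssim(T-t)^{-2/3}.
\]
This is integrable, so \(\psi v(t)\) converges in \(L^2\) as \(t\uparrow T\).
Since \(|w|\lesssim r^{-5/6}\), it follows that \(w(t)\) converges in \(L^2\)
to some \(v_*\). The difference between \(U\) and the explicit profile in the
theorem tends to zero in \(L^2\). Since \(U\rightharpoonup0\), mass
conservation gives \(\|v_0\|_2^2=M_*+\|v_*\|_2^2\).

By \eqref{eq:wsmall}, \(\alpha(\beta)^{-1}\phi\to v_*\) in \(L^2\). By
\eqref{eq:physical}, \(v_*\) belongs to \(H^{2/3}\) and is \(O(b_0^{1/2})\) in
the critical space \(\dot H^{1/2}\). The small data theory gives a global
solution.
\end{proof}

\subsection{Anomalous dissipation}

\begin{proof}[Proof of Theorem~\ref{thm:3d}(a) and (b)]
Blow-up was proved in Section~\ref{subsec:iteration}. For \(\eps>0\), one has
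\((\log\kappa)'=1-\kappa+O(b^{3/4})\). Hence eventually
\(1/2\le\kappa\le3/2\), and so \(b\asymp\eps\). Then
\(T^\eps-t\asymp\rho/\eta\asymp(\eps\eta^2)^{-1}\). Now \eqref{eq:3dsize} gives
the rate in (a), and shows that \(\cM\to0\) as \(t\uparrow T^\eps\).

Fix \(t'<T\). By \eqref{eq:before} and the local uniqueness of the
decomposition, the parameters of \(u^\eps\) converge to those of \(v\) on
\([0,t']\). Estimates \eqref{eq:time} and \eqref{eq:balance} yield
\begin{gather*}
 \limsup_{\eps\to0}|T^\eps-T|\lesssim\rho(t')/\eta(t'),\\
 \limsup_{\eps\to0}\sup_{t'\le t<T^\eps}
 \Bigl|\|u^\eps(t)\|_2^2-\cM^\eps(t)-\|v_0\|_2^2+\cM(t')\Bigr|
 \lesssim b(t')^{1/2}.
\end{gather*}
Here the parameters at \(t'\) are those of \(v\). Letting \(t'\uparrow T\), we
obtain \(T^\eps\to T\) and
\[
 \lim_{\eps\to0}\lim_{t\uparrow T^\eps}\|u^\eps(t)\|_2^2=\|v_0\|_2^2-M_*.
\]
By \eqref{eq:mass}, the total mass of the measure in (b) tends to \(M_*\). Its
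part in \(t\le t'\) tends to zero by \eqref{eq:before}. Its part in \(t\ge t'\),
\(r\ge2\rho(t')\) is controlled by \eqref{eq:outside}. Letting \(t'\uparrow T\)
again proves (b).
\end{proof}

\subsection{The limit after blow-up}

\begin{proof}[Proof of Theorem~\ref{thm:3d}(c)]
\emph{Step 1: comparison with strong solutions.}
Let \(u\) be a Leray solution that satisfies the energy inequality from time
\(t_0\). Let \(\tilde u\) be an \(H^1\) solution on a compact interval starting
at \(t_0\), and put \(z=u-\tilde u\). By parabolic regularity,
\(\tilde u\in L_t^\infty H^1\cap L_t^2H^2\subset L_t^4L_x^\infty\). Since
\(u\in L_t^4L_x^3\), we may use \(\tilde u\) as a test function. The term
quartic in \(z\) vanishes, because \(\operatorname{Re}(F(z)\bar z)=0\). Thus
\[
 \|z(t)\|_2^2+2\eps\int_{t_0}^t\|\nabla z\|_2^2
 \le\|z(t_0)\|_2^2+C\int_{t_0}^t
 \bigl(\|\tilde u\|_\infty^2\|z\|_2^2+\|\tilde u\|_\infty\|z\|_3^3\bigr).
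\]
Using \(\|z\|_3^3\lesssim\|z\|_2^{3/2}\|\nabla z\|_2^{3/2}\) and Young's
inequality, we find
\begin{equation}\label{eq:relative}
 \|z(t)\|_2^2\le\|z(t_0)\|_2^2+C\int_{t_0}^t\|\tilde u\|_\infty^2
 \bigl(1+\eps^{-3}\|\tilde u\|_\infty^2\|z\|_2^4\bigr)\|z\|_2^2.
\end{equation}
In particular, a Leray solution with datum \(u^\eps(0)\) equals the strong
solution on \([0,T^\eps)\), and we denote it by \(u^\eps\) too. It satisfies
the energy inequality from time \(t_\eps\). Convergence before \(T\) is
\eqref{eq:before}.

\medskip
\noindent\emph{Step 2: the state at time \(t_\eps\).}
For each \(t'<T\), one has \(t'<t_\eps<T^\eps\) when \(\eps\) is small. Hence
\(t_\eps\to T\). Since \(b\ge\eps/3\), formula \eqref{eq:3dsize} gives
\(\cM^\eps(t_\eps)\lesssim\eps^6\). Put
\(\phi^\eps=\alpha(\beta)^{-1}\phi(t_\eps)\). By \eqref{eq:wsmall},
\begin{equation}\label{eq:restart}
 \|u^\eps(t_\eps)-\phi^\eps\|_2\lesssim\eps^3.
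\end{equation}

Let \(\psi\in C_c^\infty(\R^3\setminus\{0\})\), and let \(t'\) be close to
\(T\). By \eqref{eq:physical} and the equation,
\(|\partial_t(u^\eps,\psi)|\le C_\psi\) on \([t',t_\eps]\). Letting
\(\eps\to0\) and then \(t'\uparrow T\), we see that
\(u^\eps(t_\eps)\rightharpoonup v_*\) in \(L^2\). The proof of (b) gives
\(\|u^\eps(t_\eps)\|_2^2\to\|v_0\|_2^2-M_*=\|v_*\|_2^2\). Therefore
\(\phi^\eps\to v_*\) strongly in \(L^2\).

\medskip
\noindent\emph{Step 3: evolution after \(t_\eps\).}
Put \(\lambda=\eps^{-4}\), and let \(P_{\le\lambda}\) be a smooth frequency
cutoff. Let \(\tilde u^\eps\) solve \eqref{eq:cgl} with
\(\tilde u^\eps(t_\eps)=P_{\le\lambda}\phi^\eps\). By \eqref{eq:physical},
this datum is small in \(\dot H^{1/2}\) and bounded in \(H^{2/3}\). By
Lemma~\ref{lem:strichartz}, the solution is global, small in \(L^5_{t,x}\),
and bounded in \(L_t^{20/9}W_x^{2/3,5}\), uniformly in \(\eps\). Since
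\(W^{2/3,5}(\R^3)\subset L^\infty\), for each fixed \(T_1>T\) we have
\begin{equation}\label{eq:L2Linf}
 \int_{t_\eps}^{T_1}\|\tilde u^\eps\|_\infty^2\lesssim1.
\end{equation}
The same bound holds for \(v^\sharp\) on \([T,T_1]\). Gronwall's inequality
gives \(\|\tilde u^\eps\|_{H^k}\lesssim\lambda^{k-2/3}\) for \(k=1,2\), and so
\[
 \|\tilde u^\eps\|_\infty^2
 \lesssim\|\tilde u^\eps\|_{H^1}\|\tilde u^\eps\|_{H^2}\lesssim\lambda^{5/3}.
\]

Apply \eqref{eq:relative} to \(z=u^\eps-\tilde u^\eps\). By
\eqref{eq:physical} and \eqref{eq:restart},
\(\|z(t_\eps)\|_2\lesssim\lambda^{-2/3}\). As long as
\(\|z\|_2\le C'\lambda^{-2/3}\), one has
\[
 \eps^{-3}\|\tilde u^\eps\|_\infty^2\|z\|_2^4\lesssim C'^4\eps.
\]
The right side of \eqref{eq:relative} is continuous in \(t\). A continuity
argument with \eqref{eq:L2Linf} therefore gives
\(\|z\|_2\lesssim\lambda^{-2/3}\) on \([t_\eps,T_1]\).

Finally, compare the Duhamel formulas for \(\tilde u^\eps(t_\eps+\cdot)\) and
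\(v^\sharp(T+\cdot)\). The data converge in \(L^2\), the semigroups converge
strongly, and \(F(v^\sharp)\) is locally in \(L_t^1L_x^2\) on \([T,\infty)\).
By \eqref{eq:L2Linf} and Gronwall's inequality, the difference tends to zero in
\(L^2\), locally uniformly in time. Since \(t_\eps\to T\), this proves (c).
\end{proof}

\section{The energy-critical limit}\label{sec:4d}

For \(d=4\), the factor in \eqref{eq:step} exceeds one. We compensate by
starting from an NLS ring with no radiation. The construction in \cite{MRS} is
restricted to energy-subcritical exponents, so we first build this ring, by the
same backward method.

\subsection{A ring without radiation}

Let \(p^\flat(t)\) solve the ODE \(\mu=0\) with \(\eps=0\), starting from
\(\beta=1/\sqrt3\) and \(b=b_0/2\). By Lemma~\ref{lem:ode}, it exists up to a
finite time \(T\). As \(t\uparrow T\), one has \(\rho^\flat,b^\flat\to0\), and
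\(\cM^\flat\) has a positive limit. Equations \eqref{eq:ode} also give
\begin{equation}\label{eq:flat}
 |\zeta^\flat|\lesssim b^\flat,\qquad b^\flat_s\le-(b^\flat)^2.
\end{equation}
Let \(U^\flat\) be the corresponding profile with \(\eps=0\). In comparisons
with \(p^\flat\), we use its rescaled time \(s\).

For another admissible path \(p(t)\), with viscosity \(\eps\ge0\), put
\[
 \delta=|\log(\eta/\eta^\flat)|+|\log(\rho/\rho^\flat)|+|\beta-\beta^\flat|
 +b^\flat|\gamma-\gamma^\flat|.
\]
By \eqref{eq:bs} and Lemma~\ref{lem:profile}, there is a smooth \(\Phi\) such
that
\begin{align*}
 \partial_t(\log\eta,\log\rho,\beta)
 &=\eta^2\bigl(b\Phi(b,\nu,\beta)+O(|\mu|)\bigr),\\
 \partial_t\gamma&=\eta^2\bigl(1+\beta^2+O(|\mu|)\bigr).
\end{align*}
Suppose that \(\delta\le b^3\). Then \(b\asymp b^\flat\) and
\(\eta\asymp\eta^\flat\). Since \(b\nu=\eps\),
\begin{equation}\label{eq:delta}
 |\partial_s\delta|\lesssim b\delta+\eps+|\mu|.
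\end{equation}
Put \(\Xi=\eta^2G\Psi\). Differentiation in the parameters gives
\begin{equation}\label{eq:lip}
 \|U_p-U^\flat\|_{k,\eta}\lesssim_kb^{-3}(\delta+\eps),\qquad
 \eta^{-2}\|\Xi-\Xi^\flat\|_{k,\eta}\lesssim_{k,N}b^N(\delta+\eps).
\end{equation}

\begin{proposition}\label{prop:pure}
There are \(t_0<T\) and a radial NLS solution \(v\in C([t_0,T);H^\infty)\)
such that \(z=v-U^\flat\) satisfies
\(\|z\|_{k,\eta^\flat}\lesssim_{k,N}(b^\flat)^N\) for all \(k,N\).
\end{proposition}

\begin{proof}
Take \(\tau_j\uparrow T\), and let \(v_j\) solve NLS with
\(v_j(\tau_j)=U^\flat(\tau_j)\). Decompose \(v_j\) backward in time. Fix
\(k\ge3\), and put \(\mathcal E=\|\phi\|_{k,\eta}+\delta\), so that
\(\mathcal E(\tau_j)=0\). While \(\mathcal E\le b^3\) and \(b\) is small in
terms of \(k\), Corollary~\ref{cor:crude} and \eqref{eq:delta} give
\[
 -\partial_s\mathcal E\le C_kb^\flat\mathcal E+C_{k,N}(b^\flat)^{N+1}.
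\]
By \eqref{eq:flat}, for \(N>C_k\),
\[
 \mathcal E(s)\lesssim_{k,N}\int_s^\infty
 \Bigl(\frac{b^\flat(s)}{b^\flat(s')}\Bigr)^{C_k}
 b^\flat(s')^{N+1}\,\mathrm ds'
 \lesssim_{k,N}b^\flat(s)^N.
\]
Taking one such \(N\ge4\) closes the bootstrap on an interval
\([t^{(k)},\tau_j]\), with \(t^{(k)}<T\) independent of \(j\). On that
interval the bound holds for every \(N\). By \eqref{eq:lip},
\(\|v_j-U^\flat\|_{k,\eta^\flat}\lesssim_{k,N}(b^\flat)^N\) there.

Put \(t_0=t^{(3)}\). By the Arzel\`a--Ascoli theorem, a subsequence converges
in \(C_{\rm loc}([t_0,T);H^2_{\rm loc})\) to a solution \(v\). The \(H^k\)
bounds near \(T\) pass to the limit. Persistence of regularity extends them to
\([t_0,T)\).
\end{proof}

The proposition holds in both dimensions. For \(d=3\), it gives data in
\(\cO\) with \(v_*=0\), so total dissipation occurs there as well.

\subsection{Total dissipation}

\begin{proof}[Proof of Theorem~\ref{thm:4d}]
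Let \(d=4\). In Proposition~\ref{prop:pure}, take \(t_0\) close to \(T\),
translate it to zero, and put \(v_0=v(0)\). Since
\(\|\nabla v\|_2\asymp\eta^\flat\to\infty\), the lifespan of \(v\) is
\([0,T)\). Constants below may depend on \(v\).

\medskip
\noindent\emph{Step 1: comparison with a polynomial loss.}
The function \(\tilde u=u^\eps-z\) has datum \(U^\flat(0)\) and solves
\eqref{eq:forced} with
\[
 h=\eps\Delta z+\bigl[F(\tilde u+z)-F(\tilde u)\bigr]
 -\bigl[F(U^\flat+z)-F(U^\flat)\bigr]+\Xi^\flat.
\]
Decompose \(\tilde u\), and put \(\mathcal E=\|\phi\|_{3,\eta}+\delta\). Then
\(\mathcal E(0)\lesssim\eps\). Assume that \(\mathcal E+\eps\le b^3\). Each
term in the difference of the two brackets contains a factor \(z\) and a factor
\(\tilde u-U^\flat\), up to conjugation. Since \(S=\eta^{-2}(h-\Xi)\),
Proposition~\ref{prop:pure} and \eqref{eq:lip} give
\[
 \|S\|_{3,\eta}\lesssim b^2(\mathcal E+\eps).
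\]
By Corollary~\ref{cor:crude} and \eqref{eq:delta},
\(\partial_s\mathcal E\le C(b^\flat\mathcal E+\eps)\). By \eqref{eq:flat} and
\eqref{eq:lip}, there is \(C_2\), independent of \(\eps\), such that
\[
 \mathcal E+\|u^\eps-v\|_{3,\eta^\flat}\lesssim\eps(b^\flat)^{-C_2}.
\]
Fix a sufficiently small \(c_0>0\), and define \(t'\) by
\(b^\flat(t')=\eps^{c_0}\). The bootstrap closes on \([0,t']\), and
\(t'\to T\). In particular \(u^\eps\to v\) in \(H^3\) on compact subsets of
\([0,T)\).

Since \(z=O((b^\flat)^\infty)\), we have
\(\|u^\eps(t')-U^\flat(t')\|_{3,\eta^\flat}\le\eps^{19/20}\). By
\eqref{eq:flat} and the implicit function theorem, \(u^\eps(t')\) itself has a
trapped decomposition, with
\begin{equation}\label{eq:entry}
 b\asymp\eps^{c_0},\qquad \cM\asymp1,\qquad
 \|w\|_{1,\eta}+\cN\le\eps^{9/10}.
\end{equation}
In particular \(\|u^\eps(t')\|_2^2-\cM(t')=O(\eps^{c_0})\).

\medskip
\noindent\emph{Step 2: reaching the viscous scale.}
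Apply Proposition~\ref{prop:step} repeatedly, starting from \(t'\). By
\eqref{eq:trapped} and \eqref{eq:bdecay},
\(\eps/3\le b\lesssim\eps^{c_0}\) throughout. Taking \(N>1/c_0\) in
\eqref{eq:step}, we obtain for small \(\eps\)
\[
 \cN_{j+1}\le2^{7/20}\cN_j+\eps,\qquad\text{and hence}\qquad
 \cN_j\lesssim2^{7j/20}\eps^{9/10}.
\]
Since \(\eta(t')\ge1\), we have \(2^j\le\eta_j\). As long as
\(\eta_j\le\eps^{-7/4}\), it follows that
\[
 \cN_j\lesssim\eps^{23/80}\ll b_j^{1/5}.
\]
The iteration therefore continues up to a time \(t_\eps<T^\eps\) at which
\(\eta\ge\eps^{-7/4}\). At that time
\[
 \cM\asymp\eta^{-2}b^{-3}\lesssim\eps^{1/2}.
\]

By \eqref{eq:balance} and \eqref{eq:entry},
\(\|u^\eps(t_\eps)\|_2^2\lesssim\eps^{c_0/2}\). By \eqref{eq:time},
\(t_\eps\to T\). Identity \eqref{eq:mass} shows that the dissipation measure on
\([0,t_\eps]\) has total mass tending to \(\|v_0\|_2^2\). By Step 1,
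\(\|u^\eps(t')\|_2\to\|v_0\|_2\), so its part in \(t\le t'\) tends to zero. By
\eqref{eq:outside}, so does its part in \(t\ge t'\), \(r\ge2\rho(t')\). Since
\(t'\to T\) and \(\rho(t')\to0\), the measure converges to
\(\|v_0\|_2^2\delta_{(T,0)}\). The last assertion of the theorem follows from
Step 1 and the bound on \(\|u^\eps(t_\eps)\|_2\).
\end{proof}

\end{document}
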